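\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Af}{\mathbf{A}_f}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\la}{\langle}
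\newcommand{\ra}{\rangle}

\begin{document}

\title{Sato--Tate groups of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J28 (primary); 11G35, 11F80, 11E12 (secondary)}
\keywords{K3 surface, Sato--Tate group, monodromy group, real multiplication, complex multiplication, quadratic form}

\begin{abstract}
We classify the Sato--Tate groups of K3 surfaces over number fields. Exactly $328$ compact groups occur on the transcendental cohomology. There are $330$ natural candidates, and two of them are ruled out by Hilbert reciprocity. The proof rests on a local-global principle which describes all algebraic monodromy groups of K3 surfaces, connected or not, in terms of lattices.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a K3 surface over a number field $K\subset\CC$. Write
\[
V=H^2(X(\CC),\QQ(1))=T\oplus P,
\]
where $P$ is spanned by the divisor classes and $T=P^\perp$. By Zarhin \cite{Z}, the Hodge endomorphisms of $T$ form a totally real or CM field $E$, and the Hodge group $H$ is a special orthogonal or unitary group over the maximal totally real subfield $E_0$. Put $m=\dim_ET$ and $s=[E_0:\QQ]$. We speak of the \emph{real case} (which includes $E=\QQ$) and of the \emph{CM case}. The rank of $T$ and \cite[Lemma 3.2]{G} impose
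\begin{equation}\label{eq:range}
m\geqslant 3,\ ms\leqslant 21\quad\text{(real case)},\qquad m\geqslant1,\ ms\leqslant 10\quad\text{(CM case)}.
\end{equation}
Bayer-Fluckiger, van Geemen and Sch\"utt \cite{BGS} proved that over $\CC$ there is no other restriction on $(E,m)$.

The arithmetic of $X$ is governed by a larger group. There is a $\QQ$-group $G_X\subset\OO(V)$ with identity component $H$ such that $G_X\otimes\QQ_\ell$ is the Zariski closure of the image of Galois, for every prime $\ell$. We call it the \emph{monodromy group} of $X$. The \emph{Sato--Tate group} $\ST(X)$ is a maximal compact subgroup of the image of $G_X(\CC)$ in $\OO(T_\CC)$. We view it as a subgroup of the compact group $\OO(r)$, $r=\dim T$, up to conjugacy. It predicts the distribution of the Euler factors of $X$; see \cite{BK,EJ1}. Which groups occur?

For abelian surfaces, Fit\'e, Kedlaya, Rotger and Sutherland \cite{FKRS} found $52$ groups, and abelian threefolds are studied in \cite{FKS}. For K3 surfaces, \cite{BGS} yields the identity components. Elsenhans and Jahnel bounded the component group from above and from below, and studied examples of Picard numbers $16$ and $17$ \cite{EJ1,EJ2}. Huang \cite{Hu} used the embedding of the component group in a wreath product to study jumps of Picard numbers. Taelman \cite{Ta} described the Galois representations that occur when $m=1$ and $K$ contains $E$. The difficulty in general is to produce surfaces for which Galois acts on $E$ in a prescribed way.

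To state the answer, let $C_n$ be the cyclic group of order $n$. The identity component of $\ST(X)$ is $\SO(m)^s$ or $\UU(m)^s$. Its normalizer in $\OO(r)$ is
\[
\OO(m)\wr S_s\qquad\text{or}\qquad(\UU(m)\rtimes C_2)\wr S_s .
\]
In both cases the component group of the normalizer is $C_2\wr S_s$. This group permutes $2s$ points, and $c=(-1,\dots,-1)$ is a central involution in it. For $\Pi\subset C_2\wr S_s$, let $S(\Pi)$ be the inverse image of $\Pi$ in the normalizer.

\medskip\noindent
THEOREM A. {\it The Sato--Tate groups of K3 surfaces over number fields are the groups $S(\Pi)$ such that $(m,s)$ satisfies \eqref{eq:range} and the group $\la\Pi,c\ra$ acts freely on the $2s$ points and is not isomorphic to $C_2^4$. There are exactly $328$ of them, $162$ in the real case and $166$ in the CM case.}

\medskip
The existence part comes from a criterion that applies to all of $H^2$. A \emph{K3 form} $(E,W)$ is a quadratic or hermitian form with the signatures of a transcendental Hodge structure. It has a transfer $T$ and a group $H$; see Section \ref{s:transfer}.

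\medskip\noindent
THEOREM B. {\it Let $(E,W)$ be a K3 form, let $V=T\oplus P$ be a rational quadratic space of signature $(3,19)$, and let $G\subset\OO(V)$ be a $\QQ$-subgroup with identity component $H$. The pair $(V,G)$ is isomorphic to $(H^2(X(\CC),\QQ(1)),G_X)$ for some K3 surface $X$ over a number field if and only if $V$ contains an even unimodular lattice $\Lambda$ with the following properties.
\begin{enumerate}
\item[(i)] $G$ fixes a vector $h\in P$ with $h^2>0$ which is orthogonal to no $(-2)$-vector of $\Lambda\cap P$.
\item[(ii)] For every prime $\ell$, every geometric component of $G$ contains an isometry of $\Lambda\otimes\ZZ_\ell$.
\end{enumerate}}

\medskip
The two exceptions in Theorem A come from an obstruction that has no counterpart over $\CC$.

\medskip\noindent
THEOREM C. {\it Let $X$ be a K3 surface over a number field $K$, and suppose that the image $\overline\Pi$ of $\Gal(\overline K/K)$ in $\Aut(E_0)$ has even order. Then $E_0$ has a finite place whose stabilizer contains a Sylow $2$-subgroup of $\overline\Pi$ and which, in the CM case, does not split in $E$.}

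\medskip
For instance, $\QQ(\sqrt{13},\sqrt{17})$ and $\QQ(\zeta_{60})$ are endomorphism fields of complex K3 surfaces by \cite{BGS}, but not of any K3 surface over $\QQ$. As an application of Theorem A, we find all possible densities of ordinary primes (Corollary \ref{cor:ord}).

We determine the groups only; equidistribution of Frobenius elements is not proved here. The field $K$ depends on the group and is not explicit. For the action on all of $H^2$, Theorem B gives a criterion, but we do not enumerate the groups. No case of the Hodge conjecture is used.

\subsection*{Strategy of proofs}
An element of the Galois group acts on $T\otimes\QQ_\ell$ by an isometry that is semilinear over $E$. Its class modulo $H$ lies in a finite group that acts freely on $2s$ points. This leaves $330$ candidates. It also shows that the local invariants of $W$ at the finite places are Galois invariant. Those at the real places are not, and the product formula gives Theorem C.

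For Theorem B we consider a component of the locus with Hodge group $H$ in a moduli space with level structure. The Hasse principle and the reciprocity law for Shimura varieties show that its translates by semilinear isometries are its Galois conjugates. The generic point of a suitable quotient then has monodromy group $G$, and we specialize.

It remains to find, for each finite group, a field and a lattice as in Theorem B. We choose fields in which $2$ splits as little as possible. The prime $2$ then absorbs the product formula, and it does no harm, because a pro-$2$ group of isometries always preserves an almost unimodular lattice. At the odd primes we glue along explicit isotropic subspaces. The use of maximal stable lattices and of even neighbours is inspired by \cite{BT}.

\subsection*{Outline of the paper}
Sections \ref{s:transfer} and \ref{s:cand} introduce semilinear isometries and count the candidates. Sections \ref{s:odd} and \ref{s:two} contain the local lattice theory. The number fields are constructed in Section \ref{s:fields} and the global lattices in Section \ref{s:global}. K3 surfaces enter in Section \ref{s:K3}. The theorems are proved in Sections \ref{s:B} and \ref{s:AC}, and Section \ref{s:ord} treats ordinary primes.

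\section{Transfer and semilinear isometries}\label{s:transfer}

\begin{defn}
A \emph{K3 form} $(E,W)$ is one of the following.
\begin{itemize}
\item A totally real field $E$ and a quadratic form $W$ over $E$ of dimension $m\geqslant3$, with signature $(2,m-2)$ at one embedding $\sigma_0$.
\item A CM field $E$ and a hermitian form $W$ over $E$ of dimension $m\geqslant1$, with signature $(1,m-1)$ at one embedding $\sigma_0$ and its conjugate.
\end{itemize}
At the other embeddings $W$ is negative definite. The \emph{transfer} $T$ is the $\QQ$-vector space $W$ with the trace of the form. We put $H=\Res_{E/\QQ}\SO(W)$ in the real case and $H=\Res_{E_0/\QQ}\UU(W)$ in the CM case.
\end{defn}

In the real case, fix a generator $w$ of $\bigwedge^m_EW$ and let $\delta\in E^\times$ be its norm. Thus $\delta$ represents $\det W$. Put $Z=E[t]/(t^2-\delta)$ in the real case and $Z=E$ in the CM case. Let $c$ be the non-trivial automorphism of $Z$ over $E_0$, and let $A$ be the centralizer of $c$ in $\Aut(Z)$.

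\begin{lemma}\label{free}
The group $A$ acts freely on the set $\mathrm{Hom}(Z,\CC)$, which has $2s$ elements.
\end{lemma}

\begin{proof}
An element with a fixed point is trivial on the field $E_0$. So it is $1$ or $c$, and $c$ has no fixed point.
\end{proof}

In the real case, $\gamma\in A$ sends $t$ to $\lambda_\gamma t$, where $\lambda_\gamma\in E$ and $\lambda_\gamma^2\delta=\gamma(\delta)$.

\begin{defn}
Let $R$ be a $\QQ$-algebra. An isometry $g$ of $T\otimes R$ has \emph{type} $\gamma\in A$ if $g(ex)=\gamma(e)g(x)$ for all $e\in E$ and if, in the real case, $g$ sends $w$ to $\lambda_\gamma w$.
\end{defn}

Types multiply, and the isometries of type $1$ form the group $H$. In the real case, any $\gamma$-semilinear isometry of $T\otimes\QQ_p$ sends $w$ to $\pm\lambda_\gamma w$ at each place above $p$. It can therefore be made of type $\gamma$ by composing with reflections.

For $\Pi\subset A$, the isometries with type in $\Pi$ form a $\QQ$-group with identity component $H$ and component group $\Pi$. Over $\CC$, the elements of $\mathrm{Hom}(Z,\CC)$ correspond to the eigenspaces of $E$ in the CM case, and to the two orientations of each eigenspace in the real case. Hence a maximal compact subgroup of the complex points is $S(\Pi)$.

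Suppose that a group $\Gamma\subset A$ also acts on a rational quadratic space $P$. An isometry of $(T\oplus P)\otimes\QQ_p$ has type $\gamma$ if it has type $\gamma$ on $T$ and acts as $\gamma$ on $P$. We call a $\ZZ_p$-lattice \emph{admissible} if, for every $\gamma\in\Gamma$, it is preserved by some isometry of type $\gamma$. These notions make sense for a form $W_p$ over $E\otimes\QQ_p$, with transfer $T_p$, even if it is not given globally. Lattices are called integral or unimodular with respect to the bilinear form, and need not be even.

We shall use the following \emph{induction principle}. Suppose that the places above $p$ are divided into blocks permuted transitively by $\Gamma$, and that isometries of all types exist. Let $B$ be the stabilizer of one block, and let $M$ be a lattice in that block which is preserved by isometries of all types in $B$. Choose isometries $g_i$ of type $\gamma_i$ from this block to each of the blocks. Then $\bigoplus g_iM$ is admissible. Indeed, if $\gamma\gamma_i=\gamma_j\beta$ and $b$ of type $\beta\in B$ preserves $M$, we can use $g_jbg_i^{-1}$ on the $i$-th block. The same argument applies to subspaces of discriminant forms.

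\section{The candidate groups}\label{s:cand}

A \emph{candidate} is a group $S(\Pi)$ such that $(m,s)$ satisfies \eqref{eq:range} and $\la\Pi,c\ra$ acts freely on the $2s$ points.

\begin{prop}\label{count}
Up to conjugacy there are $162$ candidates in the real case and $168$ in the CM case. Exactly two of them have $\la\Pi,c\ra\simeq C_2^4$.
\end{prop}

\begin{proof}
The identity component determines the case and the pair $(m,s)$. For given identity component, we have to count the groups $\Pi$ up to conjugacy in $C_2\wr S_s$, which is the centralizer of $c$ in $S_{2s}$.

The order of $\la\Pi,c\ra$ is $2k$ with $k\mid s$, and any two free actions of a finite group on $2s$ points are isomorphic. So the classes with $c\notin\Pi$ correspond to the groups of order $k$; let $a(k)$ be their number. The classes with $c\in\Pi$ correspond to the pairs $(\Gamma,c)$ of a group of order $2k$ and a central involution; let $b(k)$ be their number. These pairs are listed in Section \ref{s:fields}. With $n(s)=\sum_{k\mid s}(a(k)+b(k))$ we obtain:
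\[
\begin{array}{l|cccccccccc}
s&1&2&3&4&5&6&7&8&9&10\\\hline
a(s)&1&1&1&2&1&2&1&5&2&2\\
b(s)&1&2&1&6&1&4&1&21&2&4\\
n(s)&2&5&4&13&4&13&4&39&8&13\\
\text{number of $m$, real case}&19&8&5&3&2&1&1&0&0&0\\
\text{number of $m$, CM case}&10&5&3&2&2&1&1&1&1&1
\end{array}
\]
The totals are $162$ and $168$. If $\la\Pi,c\ra\simeq C_2^4$, then we are in the CM case with $(m,s)=(1,8)$, and $\Pi$ is either $C_2^4$ or a complement to $\la c\ra$.
\end{proof}

\section{Odd primes}\label{s:odd}

In Sections \ref{s:odd}--\ref{s:global}, $L$ is a CM field of degree $2s$ which is Galois over $\QQ$, with group $\Gamma$ and complex conjugation $c$. In the CM case we take $E=L$. In the real case we let $E$ be the fixed field of $c$, write $L=E(\sqrt{\delta_0})$, and consider forms of determinant $\delta=\pm\delta_0$, with the sign chosen so that $(-1)^m\delta$ is totally positive. In both cases $A=\Gamma$.

Let $p$ be an odd prime and $I\subset\Gamma$ an inertia group at $p$. Let $\bar I$ be its image in $\Gal(E/\QQ)$, let $k$ be the index of $\bar I$, and let $f$ be the residue degree of $p$ in $E$. Write $O=O_E\otimes\ZZ_p$, let $\dd$ be its different, and let $v$ be a place of $E$ above $p$. By Hilbert's formula, $v(\dd)$ is odd if and only if $|\bar I|$ is even. In the real case, $v(\delta)$ is odd if and only if $c\in I$.

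\begin{defn}
In the CM case, $p$ is \emph{regular} if $c\notin I$ or $m$ is even. In the real case, $p$ is \emph{regular} if $v(\delta)\equiv m\,v(\dd)\pmod 2$.
\end{defn}

A prime with inertia group of odd order is regular.

\begin{lemma}\label{regular}
If $p$ is regular, then there is a form $W_p$ such that $T_p$ contains an admissible unimodular lattice.
\end{lemma}

\begin{proof}
The transfer of a $\dd^{-1}$-modular $O$-lattice is unimodular. In the real case there is such a lattice of determinant $\delta$. It is unique up to isometry \cite[92:1]{OM} and has reflections at each place, so it is admissible.

In the CM case with $c\notin I$, take $\la a,\dots,a\ra$, where $a\in E_0\otimes\QQ_p$ generates $\dd^{-1}$. The units $\gamma(a)/a$ are norms of units, so this lattice is admissible. If $c\in I$ and $m$ is even, take a sum of hyperbolic planes $Ox\oplus\dd^{-1}y$; the group $\Gamma$ acts on it coefficientwise.
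\end{proof}

Let $\mathfrak r$ be the radical of $O$ and $\kappa=O/\mathfrak r$, an $\FF_p$-algebra of dimension $k$.

\begin{lemma}\label{irregular}
Let $p$ be irregular, and let $u\in\kappa^\times$ be a square at all places or at none. There are a form $W_p$ and an integral lattice $M\subset T_p$ with discriminant form $(\kappa,\ p^{-1}\Tr(uxy))$, with the following property: for each $\gamma\in\Gamma$, the form $\kappa$ has $\gamma$-semilinear isometries, and each of them is induced by an isometry of $M$ of type $\gamma$.
\end{lemma}

\begin{proof}
Take $M=M_1\oplus\la b\ra$, where $M_1$ is $\dd^{-1}$-modular of rank $m-1$ and $b\in E_0\otimes\QQ_p$ generates $\mathfrak r\dd^{-1}$. In the CM case such a $b$ exists because $v(\dd)$ is odd, and we take $M_1$ hyperbolic. In the real case, irregularity allows us to choose $M_1$ so that $\det M=\delta$.

The discriminant group is $\mathfrak r^{-1}/O\simeq\kappa$. Its form is $p^{-1}\Tr(u'xy)$ for some $u'$, since $c$ acts trivially on $\kappa$. Multiplying $b$ by a unit multiplies $u'$ by the residue of that unit. So we can arrange that $u'=u$, and the square class of $u$ determines $\la b\ra$ up to isometry. This class is $\Gamma$-invariant. Hence $\la b\ra$ and $M_1$ have $\gamma$-semilinear isometries for every $\gamma$.

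Two $\gamma$-semilinear isometries of $\kappa$ differ by a sign at each place, and these signs lift to $\la b\ra$. In the real case we correct the type by reflections of $M_1$.
\end{proof}

\begin{prop}\label{glue}
Let $p$ be irregular. In each of the following cases there is a form $W_p$ such that $T_p\oplus(P\otimes\QQ_p)$ contains an admissible unimodular lattice.
\begin{enumerate}
\item[(a)] $\Gamma$ is a $2$-group, $p\equiv1\pmod4$, $k>1$, and $P=0$.
\item[(b)] $p=3$, the group $\bar I$ is normal of index $4$, either $f=4$ or else $f=2$ and $\Gal(E/\QQ)/\bar I\simeq C_2^2$, and $P=0$.
\item[(c)] $k=1$, and $P=\la p\ra$ with the trivial action.
\item[(d)] $k=f=2$, $p\equiv3\pmod4$, and $P=\la p,-p\ra$, where $\Gamma$ fixes the first line and acts on the second by the non-trivial character of $\Gal(E/\QQ)/\bar I$.
\end{enumerate}
\end{prop}

\begin{proof}
We use Lemma \ref{irregular}. In (a) and (b) it suffices to find a Lagrangian subspace of $\kappa$ which, for each $\gamma$, is preserved by some $\gamma$-semilinear isometry. The corresponding overlattice of $M$ is then unimodular and admissible.

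When $f$ is even, we take $u$ to be a non-square. On a residue field $\kappa_v$ put
\[
\varphi(x)=u^{(p-1)/2}x^p .
\]
This is an isometry, semilinear for Frobenius, and $\varphi^f=u^{(p^f-1)/2}=-1$.

(a) Let $i\in\FF_p$ satisfy $i^2=-1$. If $f$ is even, the $i$-eigenspace of $\varphi^{f/2}$ is a $\varphi$-stable Lagrangian in $\kappa_v$, and we apply the induction principle. If $f=1$, take $u=1$ and choose a subgroup $B$ of $\Gal(E/\QQ)$ containing $\bar I$ with index $2$. It permutes a block of two places, which carries the form $x^2+y^2$. The line spanned by $(1,i)$ is isotropic and stable under $(x,y)\mapsto(-y,x)$. We apply the induction principle again.

(b) Let $f=4$. Over $\FF_3$ we have $t^4+1=(t^2+t-1)(t^2-t-1)$, and inversion exchanges the roots of the two factors. Hence the kernel of $\varphi^2+\varphi-1$ is a $\varphi$-stable Lagrangian.

Let $f=2$. Identify the two residue fields by an element $\gamma_1$ that exchanges the two places, and take the same $u$ on both. The plane $\kappa_v$ is a line over $\FF_3[\varphi]\simeq\FF_9$, and its form is a multiple of the norm form. Let $\iota$ be the composite of a reflection of $\kappa_v$ with $1+\varphi$. Then $\iota$ multiplies the form by $-1$, and $\iota\varphi=-\varphi\iota$, $\iota^2=-1$. So the graph of $\iota$ is a Lagrangian. It is stable under $(\varphi,-\varphi)$, which lifts Frobenius, and under $(x,y)\mapsto(y,-x)$, which lifts $\gamma_1$.

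(c) Choose $u$ so that $\kappa=\FF_p$ is anti-isometric to the discriminant form of $\la p\ra$, and glue. The identity of $\kappa$ is $\gamma$-semilinear for every $\gamma$.

(d) Take $u=1$. The two eigenlines of Frobenius on $\kappa$ represent the two square classes, and so do the discriminant forms of $\la p\ra$ and $\la-p\ra$. So we can glue each eigenline to one of these. Either Frobenius or its negative acts by $-1$ on the line glued to $\la-p\ra$ and by $+1$ on the other.
\end{proof}

\section{The prime \texorpdfstring{$2$}{2}}\label{s:two}

\begin{lemma}\label{pro2}
A pro-$2$ group $U$ of isometries of a quadratic space over $\QQ_2$ preserves an integral lattice whose discriminant group has order at most $2$. This lattice is unimodular if the determinant of the space has even valuation.
\end{lemma}

\begin{proof}
Take a maximal $U$-stable integral lattice, with discriminant form $(D,b)$. Then $D$ has no non-zero $U$-stable isotropic subgroup. If $D$ had exponent $2^j$ with $j\geqslant2$, then $2^{j-1}D$ would be one. So $2D=0$, and $x\mapsto b(x,x)$ is a homomorphism to $\frac12\ZZ/\ZZ$. If its kernel were non-zero, it would contain a non-zero vector fixed by $U$, and this vector would span an isotropic subgroup. Hence $|D|\leqslant2$.
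\end{proof}

At a place $v$ of $E_0$, a form of given dimension has a \emph{local invariant} in $\ZZ/2\ZZ$. In the real case, where the determinant $\delta$ is fixed, it is the Hasse invariant. In the CM case it is the class of the determinant modulo norms. At a finite place it determines the form.

\begin{prop}\label{two}
Suppose that the decomposition groups of $2$ in $\Gamma$ are Sylow $2$-subgroups, and that $W_2$ has the same local invariant at all places above $2$. Let $T_v$ be the transfer of $W_2$ at one such place.

If $\det T_v$ has even valuation, then $T_2$ contains an admissible unimodular lattice. If the valuation is odd, the same holds after adding one line $\la2\ra$ for each place above $2$, these lines being permuted like the places. One may also use $\la-2\ra$ in place of $\la2\ra$.
\end{prop}

\begin{proof}
Isometries of all types exist because the local invariants agree. The stabilizer $B\subset\Gamma$ of $v$ is a $2$-group containing $c$.

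Some lattice in $W_v$ is preserved by isometries of all types in $B$. In the real case take a maximal lattice. It is unique up to isometry \cite[91:2]{OM}, and it is preserved by the reflection in a vector whose norm has minimal valuation. In the CM case take $\la1,\dots,1,a\ra$. Here $E_v$ is a field, and $\gamma(a)/a$ is a unit and a norm, hence the norm of a unit.

The isometries of this lattice with type in $B$ thus form a profinite group mapping onto $B$. A Sylow pro-$2$ subgroup still maps onto $B$. Apply Lemma \ref{pro2} to its action on $T_v$, or on $T_v\oplus\la\pm2\ra$, and conclude by the induction principle.
\end{proof}

\section{Number fields}\label{s:fields}

We now choose the field $L$ for each pair $(\Gamma,c)$. We write $D_n$, $Q_n$, $SD_n$ and $M_n$ for the dihedral, quaternion, semidihedral and modular groups of order $n$. For $n=4,8,16$, let $K_n$ be the cyclic CM subfield of degree $n$ of $\QQ(\zeta_{4n})$. The first lemma is a simple case of the Scholz--Reichardt method.

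\begin{lemma}\label{meta}
Let $p\in\{3,5\}$, and let $\Gamma=\la\sigma,\tau\ra$ be a finite $2$-group with $\sigma\tau\sigma^{-1}=\tau^p$. There is a totally real Galois field $F(\Gamma)$ with group $\Gamma$, unramified outside $2p$, in which $\tau$ generates an inertia group at $p$ and $\sigma$ is a Frobenius element.
\end{lemma}

\begin{proof}
The pair $(\sigma,\tau)$ defines a tame homomorphism from the Galois group of $\QQ_p$ onto $\Gamma$. We extend it to $\Gal(\Qb/\QQ)$, without ramification outside $2p$ or at infinity, by induction on $|\Gamma|$.

Suppose that this has been done modulo a central subgroup of order $2$. The obstruction to lifting lies in the Brauer group of $\QQ$. It vanishes at every place other than $2$, hence it vanishes. Twisting a lift by a quadratic character, we remove the ramification outside $2p$ and at infinity. At $p$ the lift now differs from the prescribed one by a quadratic character. Since $1,2,p,2p$ represent the square classes of $\QQ_p$, a twist by the character of one of these numbers completes the step.
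\end{proof}

Let $F$ be a totally real Galois field whose group is a $2$-group $\Gamma$, and let $c$ be a central involution in the Frattini subgroup. Twist the homomorphism onto $\Gamma$ by the character of $\QQ(i)$, with values in $\la c\ra$. This gives a CM field $F^c$ with group $\Gamma$ and complex conjugation $c$. It has the same quadratic subfields as $F$ and the same inertia groups at odd primes.

\begin{prop}\label{fields2}
Let $\Gamma\not\simeq C_2^4$ be a $2$-group of order at most $16$, and let $c$ be a central involution. There is a field $L$ with group $(\Gamma,c)$ that has a single place above $2$ and satisfies the following, in either case and for every $m$ as in \eqref{eq:range}. Each irregular prime is as in {\rm(a)}, {\rm(b)} or {\rm(d)} of Proposition \ref{glue}. At most one is as in {\rm(d)}, and then $r\leqslant16$.
\end{prop}

\begin{proof}
Table \ref{table} lists all the pairs: $1$, $2$, $6$ and $20$ pairs of orders $2$, $4$, $8$ and $16$. In Lemma \ref{meta} we use $p=3$ and $\tau$ of order $4$ for $D_8$, $Q_8$ and $C_4\rtimes C_4$. We use $\tau$ of order $8$, with $p=3$ for $SD_{16}$ and $p=5$ for $M_{16}$.

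\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
$\Gamma$ and $c$ & $L$ & radicands & primes $3,7$\\\hline
$C_2$ & $\QQ(i)$ & $-1$ &\\
$C_4$, $C_8$, $C_{16}$ & $K_4$, $K_8$, $K_{16}$ & $2$ &\\
$C_2^2$, $C_4\times C_2$, $C_8\times C_2$; $c$ no square & $\QQ(\zeta_8)$, $\QQ(\zeta_{16})$, $\QQ(\zeta_{32})$ & $-1,2$ &\\
$C_4\times C_2$, $C_8\times C_2$; $c$ a square & $K_4(\sqrt5)$, $K_8(\sqrt5)$ & $2,5$ &\\
$C_2^3$, $C_4\times C_2^2$; $c$ no square & $\QQ(\zeta_8,\sqrt5)$, $\QQ(\zeta_{16},\sqrt5)$ & $-1,2,5$ &\\
$C_4\times C_2^2$; $c$ a square & $K_4(\sqrt3,\sqrt5)$ & $2,3,5$ &\\
$C_4^2$ & $K_4(\zeta_5)$ & $2,5$ &\\
$D_8$, $Q_8$, $SD_{16}$ & $F(\Gamma)^c$ & $2,3$ & $3$: (d)\\
$C_4\rtimes C_4$; three classes of $c$ & $F(\Gamma)^c$ & $2,3$ & $3$: (b)\\
$M_{16}$ & $F(\Gamma)^c$ & $2,5$ &\\
$J\times C_2$, $J=D_8,Q_8$; $c$ a square & $F(J)^c(\sqrt5)$ & $2,3,5$ & $3$: (b)\\
$J\times C_2$, $J=D_8,Q_8$; $c$ no square & $F(J)(i)$ & $-1,2,3$ &\\
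central product $C_4\circ D_8$ & see (i) & $2,3,5$ & $3$: (b)\\
$C_2^2\rtimes C_4$; two classes of $c$ & see (ii) & $2,7$ &\\
$D_{16}$, $Q_{16}$ & see (iii) & $5$, $7$ or $14$ & $7$: (d)\\\hline
\end{tabular}
\medskip
\caption{The fields for $2$-groups}\label{table}
\end{table}

(i) The field $F(D_8)(\zeta_5)$ has group $D_8\times C_4$. Take the fixed field of the product of the central involutions of the two factors.

(ii) The Galois closure of $\QQ(\sqrt{3+\sqrt2})$ is totally real and unramified outside $14$. It has group $D_8$ and is biquadratic over $\QQ(\sqrt2)$. Its compositum $F$ with the real subfield of $\QQ(\zeta_{16})$ has group $C_2^2\rtimes C_4$, whose centre is its Frattini subgroup. Take $L=F^c$. The inertia group at $7$ has order $2$ and moves $\sqrt7$, so it does not contain $c$.

(iii) Let $\varepsilon=(1+\sqrt5)/2$ and $R=\ZZ[\varepsilon]$. Choose a faithful character $\psi_7$ of $(R/7)^\times/\FF_7^\times\simeq C_8$. The map $x\mapsto x/\bar x$ identifies $(R\otimes\ZZ_2)^\times/\ZZ_2^\times$ with the group of elements of norm one, which is $\mu_6\times\ZZ_2$. Since $(\varepsilon/\bar\varepsilon)^3=-(9+4\sqrt5)$, the image of $\varepsilon$ generates the factor $\ZZ_2$. So this group has a character $\psi_2$ of order dividing $8$ with $\psi_2(\varepsilon)\psi_7(\varepsilon)=1$.

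The product $\psi_2\psi_7$ is a ring class character of $\QQ(\sqrt5)$. It defines a totally real field $F$ with group $D_{16}$, unramified outside $70$ and containing $\sqrt7$ or $\sqrt{14}$. At $7$ the inertia group is $C_8$, and $7$ is inert in $\QQ(\sqrt5)$. For $D_{16}$ take $L=F^c$. The field $F(\zeta_5)$ has group $C_8\rtimes C_4$. The fixed field of the product of the involutions of $C_8$ and $C_4$ is a CM field with group $Q_{16}$, and it has the same inertia at $7$.

The third column of the table gives numbers whose square roots generate the maximal multiquadratic subfield of $L$. In each row they are independent in $\QQ_2^\times/\QQ_2^{\times2}$. So the decomposition group of $2$ maps onto the Frattini quotient of $\Gamma$, and hence equals $\Gamma$.

Only $3$, $5$ and $7$ can be irregular. If $5$ is irregular, it is as in (a), because $E$ contains a quadratic field unramified at $5$. The primes $3$ and $7$ ramify only for $D_8$, $Q_8$ and groups of order $16$; the latter arise only in the CM case, with $m=1$. Where the last column is empty, the inertia groups at $3$ and $7$ do not contain $c$, so these primes are regular. The other entries follow from the inertia groups and Frobenius elements described above. For $C_4\rtimes C_4$, the prime $3$ is irregular only if $c=\tau^2$, and then $f=4$. In the other rows marked (b), the fixed field of inertia is $\QQ(\sqrt2,\sqrt5)$.

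Finally, for $D_8$ and $Q_8$ the prime $3$ is irregular only when $m=1$ in the CM case, or $m=4$ in the real case, where $E=\QQ(\sqrt2,\sqrt3)$. So $r\leqslant16$ whenever (d) is needed.
\end{proof}

The remaining pairs of order at most $20$ have the form $\Gamma=C\rtimes\Gamma_2$, with $|C|$ odd and $\Gamma_2$ a $2$-group. Either $\Gamma_2=C_2$ and $C$ is one of $C_3,C_5,C_7,C_9,C_3^2$, with trivial action. Or $\Gamma_2$ is $C_2^2$ or $C_4$, and $C=C_q$ with $q\in\{3,5\}$; here $\Gamma_2/\la c\ra$ acts trivially or by inversion.

\begin{prop}\label{fieldsodd}
For each of these pairs there is a field $L$ in which the decomposition groups of $2$ are Sylow $2$-subgroups and which satisfies the following, in either case and for every $m$ as in \eqref{eq:range}. There is at most one irregular prime, and it is as in {\rm(c)} of Proposition \ref{glue}. The valuation of $\det T_v$ at $v\mid2$ is even, except in the CM case with $\Gamma_2=C_4$ and $q=3$, where $r=12$ and there is no irregular prime.
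\end{prop}

\begin{proof}
We take $L=L_2F$, where
\[
L_2=\QQ(i),\quad\QQ(\zeta_{12}),\quad K_4,\quad\QQ(\zeta_5)
\]
for $\Gamma_2=C_2$, for $\Gamma_2=C_2^2$, for $(\Gamma_2,q)=(C_4,3)$ and for $(\Gamma_2,q)=(C_4,5)$ respectively. Each of these fields has one place above $2$.

If the action on $C$ is trivial, put $F_0=\QQ$ and let $F$ be abelian with group $C$. Otherwise let $F_0$ be the real quadratic subfield of $L_2$, and let $F\supset F_0$ be dihedral of degree $2q$. We ask that the place above $2$ split completely in $F/F_0$. If $q$ ramifies in $L_2$, we also ask that $F/F_0$ be ramified at $q$.

Such fields exist by the Grunwald--Wang theorem \cite[9.2.8]{NSW}. In the dihedral case one uses $\chi/\chi'$, where $\chi$ is a character of $F_0$ of order $q$, trivial at $2$, and $\chi'$ is its conjugate. If $q$ ramifies in $F_0$, one prescribes $\chi$ on the units at $q$ to be a faithful character of $(O_{F_0}/q)^\times/\FF_q^\times$, a group on which conjugation acts by inversion. Otherwise one prescribes $\chi\neq\chi'$ at a split prime.

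The odd primes that are unramified in $L_2$ are regular. For $L_2=\QQ(\zeta_5)$ only the CM case arises, and $5$ is totally ramified. For $L_2=\QQ(\zeta_{12})$, the inertia group at $3$ does not contain $c$, so $3$ is regular in the CM case. In the real case we have $q=3$, and $3$ is totally ramified in $E$.

The completion of $E$ at $v$ is that of $E\cap L_2$; let $\Delta$ be the discriminant of the latter field. By \cite[Lemma 7.1]{BGS}, $\det T_v$ is $\pm\Delta^m$ in the CM case and $\Delta^m\mathrm N(\delta)$ in the real case, the norm being taken from $E\cap L_2$. In the CM case, $\Delta$ is $-4$, $144$, $2^{11}$ or $125$. In the real case, $(\Delta,\delta)$ is $(1,\pm1)$, $(12,\pm1)$ or $(8,-2-\sqrt2)$, and $m=3$ in the last instance. The claim follows.
\end{proof}

\section{Admissible K3 lattices}\label{s:global}

\begin{theo}\label{lattice}
Let $(m,s)$ satisfy \eqref{eq:range}, in either case. Let $\Gamma\not\simeq C_2^4$ be a group of order $2s$ with a central involution $c$. Then there exist
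\begin{itemize}
\item a K3 form $(E,W)$ of dimension $m$ with $(A,c)\simeq(\Gamma,c)$,
\item a rational quadratic space $P$ with an action of $\Gamma$, such that $T\oplus P$ has signature $(3,19)$,
\item an even unimodular lattice $\Lambda\subset T\oplus P$ that is admissible at every prime,
\item a $\Gamma$-invariant vector $h\in P$ with $h^2>0$, orthogonal to no $(-2)$-vector of $\Lambda\cap P$.
\end{itemize}
\end{theo}

\begin{proof}
Take $L$ from Proposition \ref{fields2} or \ref{fieldsodd}.

\smallskip
\emph{The form $W$.} At the odd primes we prescribe the forms of Lemma \ref{regular} and Proposition \ref{glue}. At the real places we prescribe the signatures of a K3 form. The number of places of $E_0$ above $2$ is odd, and both local invariants are possible at each of them: either $m\geqslant3$, or these places do not split in $E$. We give them all the same invariant, chosen so that the product formula holds. By \cite[71:19 and 72:1]{OM}, there is a global form $W$ with these localizations.

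\smallskip
\emph{A unimodular lattice.} Define a space $P'$ as follows.
\begin{itemize}
\item Let $\Gamma$ be a $2$-group. Choose $a\in\{1,2\}$ so that $a\det T$ has even $2$-adic valuation. Put $P'=\la p,-p,-a\ra$ if there is a prime $p$ as in (d), and $P'=\la a\ra$ otherwise.
\item Let $\Gamma$ not be a $2$-group. Put $P'=\la p\ra$ if there is a prime $p$ as in (c). Put $P'=\la1,-2,-2,-2\ra$ in the exceptional case of Proposition \ref{fieldsodd}, and $P'=\la1\ra$ otherwise.
\end{itemize}
The group $\Gamma$ acts on $P'$ as in Propositions \ref{glue} and \ref{two}, and trivially on the remaining lines. In particular it fixes the unique positive line of the diagonalization.

By Lemma \ref{regular} and Propositions \ref{glue} and \ref{two}, the space $T\oplus P'$ contains an admissible unimodular lattice at every prime. At almost all primes we may use the completion of one fixed global lattice. So these local lattices come from a unimodular lattice $N'\subset T\oplus P'$.

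Put $j=22-r-\dim P'$, $P=P'\oplus\la-1\ra^j$ and $N=N'\oplus\la-1\ra^j$. We have $j\geqslant1$ unless $r=21$, in which case $P=\la1\ra$. So $N$ is an odd unimodular lattice of signature $(3,19)$.

\smallskip
\emph{An even lattice.} Let $N_0$ be the even sublattice of $N$, and let $y\in N$ be a characteristic vector. As $3-19\equiv0\pmod8$, the lattice $N_0$ has exactly two even unimodular overlattices. They are obtained by adjoining $y/2$ and $y/2+e$, where $e\in N$ has odd norm. Let $\Lambda$ be one of them. It agrees with $N$ at all odd primes. The isometries of $N\otimes\ZZ_2$ permute the two overlattices through a character $\theta$, and the reflection in a vector of norm $-1$ exchanges them.

Suppose that $j\geqslant1$. Let $U$ be the group of isometries of $N'\otimes\ZZ_2$ that have a type; it maps onto $\Gamma$. If $\theta$ is non-trivial on the elements of type $1$, then every type is represented in the kernel of $\theta$, and we let $\Gamma$ act trivially on $\la-1\ra^j$. Otherwise $\theta|_U$ factors through $\Gamma$. We then let $\Gamma$ act by $\theta$ on one line $\la-1\ra$ and trivially on the others. In both cases $\Lambda$ is admissible.

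Suppose that $r=21$. Then $\Gamma=C_s\times\la c\ra$ with $s$ odd, and $2$ splits completely in $E$. The squares of the typed isometries of $N\otimes\ZZ_2$ preserve $\Lambda\otimes\ZZ_2$ and provide all types in $C_s$. At each place $v\mid2$, the lattice $N$ has a unimodular summand in $W_v$ of odd rank $m\geqslant3$. This summand is diagonalizable, and two of its diagonal entries are congruent modulo $4$. So it contains a vector $x_v$ whose norm is twice a unit. The vectors $x_v$ lie in $\Lambda\otimes\ZZ_2$. Hence the product of the reflections in them preserves $\Lambda\otimes\ZZ_2$, and it has type $c$.

\smallskip
\emph{The vector $h$.} The group $\Gamma$ preserves $\Lambda\cap P$ and a component of its positive cone. The group of all isometries with this property is the semidirect product of the Weyl group and the stabilizer of a chamber. We replace the action of $\Gamma$ on $P$ by its projection to that stabilizer. Reflections in $(-2)$-vectors of $\Lambda\cap P$ preserve $\Lambda$ and fix $T$, so $\Lambda$ remains admissible. Let $h$ be the sum of the $\Gamma$-orbit of a rational point in the interior of the chamber.
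\end{proof}

\section{K3 surfaces and their monodromy groups}\label{s:K3}

Let $X$ be a complex projective K3 surface. By \cite{Z}, its transcendental part $T$ is the transfer of a K3 form $(E,W)$, its Hodge group is $H$, and $E$ acts on $H^{2,0}(X)$ through $\sigma_0$. In the real case, $\bigwedge_E^mW$ is a direct summand of $T^{\otimes m}$ and consists of Hodge classes. We use two known results.

\begin{theo}[Deligne; see {\cite[II, 6.26]{DMOS}}]\label{abs}
The Hodge classes in the tensor powers of $H^2(X,\QQ(1))$ are absolute Hodge. In particular, for $\tau\in\Aut(\CC)$, the canonical isometry
\[
\tau_*\colon H^2(X,\Af(1))\longrightarrow H^2(X^\tau,\Af(1))
\]
sends rational Hodge tensors to rational Hodge tensors. If $e\in E$, then $\tau_*e$ acts on $H^{2,0}(X^\tau)$ by $\tau\sigma_0(e)$.
\end{theo}

\begin{theo}[Tankeev \cite{Tk}, Andr\'e \cite{An}]\label{MT}
If $X$ is defined over a finitely generated field $K\subset\CC$, then the Zariski closure of the image of $\Gal(\overline K/K)$ in $\OO(V\otimes\QQ_\ell)$ has identity component $H\otimes\QQ_\ell$.
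\end{theo}

We now let types take values in $A\times\OO(P)$, the second entry being the action on $P$. For a finite subgroup $\Pi\subset A\times\OO(P)$, let $G_\Pi\subset\OO(V)$ be the group of isometries with type in $\Pi$.

Let $X$ be defined over a finitely generated field $K$. By Theorem \ref{abs}, each element of the Galois group has a type, and this type does not depend on $\ell$. The types that occur form a finite group $\Pi_X$. By Theorem \ref{MT}, the monodromy group is $G_X=G_{\Pi_X}$. Hence $\ST(X)=S(\Pi)$, where $\Pi$ is the image of $\Pi_X$ in $A$. Lemma \ref{free} now gives the following; compare \cite{EJ1,EJ2,Hu}.

\begin{coro}\label{necessary}
The Sato--Tate group of a K3 surface over a number field is a candidate.\qed
\end{coro}

\section{Proof of Theorem B}\label{s:B}

For necessity, take $\Lambda=H^2(X(\CC),\ZZ(1))$ and let $h$ be an ample class defined over $K$. The Galois group preserves $\Lambda\otimes\ZZ_\ell$ and meets every component of $G_X$.

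Conversely, suppose that $\Lambda$ and $h$ are given, with $h$ primitive in $\Lambda$. By (ii), each component of $G$ is defined over every $\QQ_\ell$, hence over $\QQ$. The group $G$ normalizes $H$. So it preserves $P$, the commutant $E$ of $H$ on $T$ and, in the real case, the line $\bigwedge^m_EW$. Each component acts on these by rational maps. Thus $G=G_\Pi$ for a finite group $\Pi\subset A\times\OO(P)$.

Put $\hat\Lambda=\Lambda\otimes\hat\ZZ$. Let $U\subset\OO(\hat\Lambda)$ consist of the elements that have the same type in $\Pi$ at all primes. It fixes $h$, and by (ii) it maps onto $\Pi$. Let $\bar U$ be its image in $\OO(\Lambda/3\Lambda)$.

\subsection{The moduli space}
Let $\mathcal M$ be the fine moduli space over $\QQ$ of triples $(X,\lambda,\bar\eta)$. Here $(X,\lambda)$ is a primitively polarized K3 surface, and $\bar\eta$ is the reduction modulo $3$ of an isometry $\eta\colon\hat\Lambda\to H^2(X,\hat\ZZ(1))$ with $\eta(h)=\lambda$. The group $\bar U$ acts on $\mathcal M$ over $\QQ$, by changing $\bar\eta$.

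Let $\Sh$ be the Shimura variety of $\SO(h^\perp)$, of level the group of elements that preserve $\hat\Lambda$ and are trivial modulo $3$. The period map is an open immersion $\mathcal M\to\Sh$ defined over $\QQ$; see \cite{R} and \cite[\S5]{Ta}. It sends a triple to $[\alpha^{-1}H^{2,0}(X),\,\alpha^{-1}\eta]$. Here $\eta$ is a lift of $\bar\eta$ and $\alpha\colon V\to H^2(X,\QQ(1))$ is a rational isometry with $\alpha(h)=\lambda$, chosen so that $\alpha^{-1}\eta$ has determinant $1$.

Let $D$ be the set of Hodge structures of K3 type on $V$, polarized on $T$, whose $(2,0)$-part lies in the $\sigma_0$-eigenspace of $E$ in $T_\CC$. Then $(H,D)$ is a Shimura datum. At the induced level, we get a finite morphism $\Sh(H,D)\to\Sh$, defined over $\sigma_0(E)$.

Fix a component $D^+$ of $D$, and let $Y$ be the intersection of $\mathcal M$ with the image of $D^+\times\{1\}$. A very general point of $D^+$ has Hodge group $H$ (see \cite[\S13]{BGS}) and Picard lattice $\Lambda\cap P$. By (i) and the surjectivity of the period map, $Y$ is not empty. It is an irreducible closed subvariety of $\mathcal M_{\Qb}$.

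\begin{lemma}\label{trans}
The group $\Gal(\Qb/\sigma_0E)$ acts transitively on the geometric components of $\Sh(H,D)$.
\end{lemma}

\begin{proof}
We apply Deligne's reciprocity law for components \cite[2.6.3]{D}. In the CM case the derived group of $H$ is simply connected. The determinant identifies the set of components with a quotient of the group of finite id\`eles of $E$ of norm one. A finite id\`ele $x$ of $E$ acts through multiplication by $(x/\bar x)^{\pm1}$, and Hilbert's Theorem 90 gives transitivity.

In the real case $\Sh(H,D)$ is covered by a Shimura variety for $\Res_{E/\QQ}\mathrm{GSpin}(W)$. The spinor norm identifies the set of components of this cover with a quotient of the group of finite id\`eles of $E$. An id\`ele $x$ acts through multiplication by $x^{\pm1}$.
\end{proof}

\begin{prop}\label{conj}
For every $u\in U$, the translate $Yu$ is a Galois conjugate of $Y$.
\end{prop}

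\begin{proof}
Let $x\in Y(\CC)$ be generic over $\Qb$, with Hodge group $H$. It is given by a surface $X$ and a marking $\eta\colon\Lambda\to H^2(X,\ZZ(1))$ with period in $D^+$. Let $u$ act on $E$ by $\gamma$. Choose $\tau\in\Aut(\CC)$ with $\tau\sigma_0\gamma=\sigma_0$, and put
\[
\eta'=\tau_*\,\eta\,u\colon\ \hat\Lambda\longrightarrow H^2(X^\tau,\hat\ZZ(1)).
\]
By Theorem \ref{abs}, $\eta'$ maps $P$ onto the rational Picard group of $X^\tau$, and it maps $E$ onto the field of Hodge endomorphisms. Under this identification $e\in E$ acts on $H^{2,0}(X^\tau)$ by $\tau\sigma_0\gamma(e)=\sigma_0(e)$.

So the transcendental part of $X^\tau$ is the transfer of a form $W'$ over $E$ that has the same signature as $W$ at each real place of $E_0$. At the finite places, $\eta'$ identifies $W$ with $W'$. The Hasse principle gives an isometry $\alpha\colon W\to W'$. In the real case $\eta'(w)$ is rational and has norm $\delta$. So $\alpha(w)=\pm\eta'(w)$, and we make the sign positive by composing with a reflection.

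Extend $\alpha$ to $V$ by $\eta'|_P$. Then $\alpha^{-1}\eta'\in H(\Af)$ and $\alpha^{-1}H^{2,0}(X^\tau)\in D$. Hence $x^\tau u$ lies in the image of a component of $\Sh(H,D)$. By Lemma \ref{trans}, it lies in $\tau'Y$ for some $\tau'\in\Gal(\Qb/\QQ)$. But $x^\tau u$ is a generic point of $(\tau Y)u$, which has the same dimension as $\tau'Y$. Therefore $(\tau Y)u=\tau'Y$, and $Yu=\tau^{-1}\tau'Y$.
\end{proof}

\subsection{Descent}
Let $\mathbb A$ be the affine space of the regular representation of $\bar U$. The group $\bar U$ acts freely on $\mathcal M\times\mathbb A^\circ$, for a dense open subset $\mathbb A^\circ$. The universal polarized surface descends to the quotient.

Choose a complex point $y$ of $Y\times\mathbb A^\circ$ which is generic over $\Qb$ and has Hodge group $H$. Let $K\subset\CC$ be the residue field of its image in the quotient. This field is finitely generated, and we get a K3 surface $X$ over $K$, with a marking by $\Lambda$.

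The image of $\Gal(\overline K/K)$ in $\OO(\Lambda/3\Lambda)$ consists of those $u\in\bar U$ for which $yu$ is conjugate to $y$ under $\Aut(\CC)$. The point $yu$ is generic in $Yu\times\mathbb A^\circ$. So Proposition \ref{conj} shows that the image is all of $\bar U$.

We claim that an element of the Galois group and an element of $U$ that agree modulo $3$ have the same type. Their quotient $g$ is an isometry of $\Lambda\otimes\ZZ_3$ that has a type, fixes $h$, and is congruent to $1$ modulo $3$. It acts on the lattices $\Lambda\cap P$ and $E\cap\mathrm{End}(\Lambda\cap T)$ by automorphisms of finite order that are trivial modulo $3$. By Minkowski's lemma, it acts trivially on both. So its type is $(1,1)$ or $(c,1)$. The second is impossible, because $g$ lies in a pro-$3$ group. This proves the claim, and hence $G_X=G_\Pi$.

\subsection{Specialization}
Spread $X$ out over a smooth $\QQ$-variety with function field $K$. By Hilbert's irreducibility theorem for $\ell$-adic Lie extensions \cite[\S10.6]{Se1}, some closed fibre $X_0$ has the same $3$-adic Galois image as $X$. Identify the cohomology of $X_0$ with $V$ by parallel transport along a path in the complex points of the base. Then $G_{X_0}$ and $G_\Pi$ are $\QQ$-subgroups of $\OO(V)$ that agree over $\QQ_3$, so they are equal. The surface $X_0$ is defined over a number field. \qed

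\section{Proof of Theorems A and C}\label{s:AC}

\subsection{Proof of Theorem C}
Let $\epsilon_v\in\ZZ/2\ZZ$ be the local invariant of $W$ at a place $v$ of $E_0$. The Galois group acts on $W\otimes\QQ_\ell$ by semilinear isometries, for every $\ell$. So $\epsilon_v$ is constant on each $\overline\Pi$-orbit of finite places.

The order of $\overline\Pi$ divides $s$, so $s$ is even. At $s-1$ of the real places $W$ is negative definite, and the invariants there agree. At the remaining real place the invariant is different. Indeed, in the CM case the determinant has the opposite sign, and in the real case $\binom m2-\binom{m-2}2$ is odd. So the invariants at the real places add up to $1$.

By Hilbert reciprocity, the number of finite places with $\epsilon_v=1$ is odd. Hence some orbit of such places has odd cardinality. The stabilizer of a place in this orbit contains a Sylow $2$-subgroup of $\overline\Pi$. In the CM case this place does not split in $E$, since $\epsilon_v\neq0$. \qed

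\begin{example}
If $X$ is defined over $\QQ$, then Theorem \ref{abs} shows that $E$ is Galois over $\QQ$ and that $\overline\Pi=\Gal(E_0/\QQ)$. If moreover $s$ is even and $[E:\QQ]$ is a power of $2$, then Theorem C says that some prime has a single place above it in $E$.

All decomposition groups of $\QQ(\sqrt{13},\sqrt{17})$ have order at most $2$, and all those of $\QQ(\zeta_{60})$ have order at most $8$. So neither field is the endomorphism field of a K3 surface over $\QQ$.
\end{example}

\subsection{Proof of Theorem A}
By Corollary \ref{necessary}, $\ST(X)$ is a candidate $S(\Pi)$. Suppose that $\la\Pi,c\ra\simeq C_2^4$. Then $E$ is a CM field of degree $16$, Galois over $\QQ$ with this group, and $\overline\Pi=\Gal(E_0/\QQ)$. By Theorem C, some prime $p$ has a single place above it in $E$. Thus $\QQ_p$ has a Galois extension with group $C_2^4$. This is impossible, because $\QQ_p$ has at most $8$ square classes.

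Now let $S(\Pi)$ be any other candidate, and let $\Gamma_0=\la\Pi,c\ra$ have order $2k$. Put $\Gamma=\Gamma_0\times C_{s/k}$. If this group is $C_2^4$, then $\Gamma_0\simeq C_2^3$, and we embed $\Gamma_0$ in $\Gamma=C_4\times C_2^2$ instead. In all cases $\Gamma$ has order $2s$, contains $c$ in its centre, and is not $C_2^4$.

Theorem \ref{lattice} provides $W$, $P$, $\Lambda$ and $h$ for $(\Gamma,c)$ and $m$. Let $G\subset\OO(T\oplus P)$ be the group of isometries whose type lies in the subgroup $\Pi$ of $\Gamma$. It satisfies the conditions of Theorem B. So $G=G_X$ for a K3 surface $X$ over a number field, and $\ST(X)=S(\Pi)$. By Proposition \ref{count}, the number of groups is $162+168-2=328$. \qed

\section{Ordinary primes}\label{s:ord}

After a finite extension of the base field, the ordinary primes of a K3 surface have density one \cite{BZ}. Over the field itself, the density can be read off from the Sato--Tate group by the method that Sawin \cite{Sa} used for abelian surfaces. Theorem A then tells us which values occur.

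\begin{coro}\label{cor:ord}
The densities of the sets of ordinary primes of K3 surfaces over number fields are exactly the numbers $1/n$ with
\[
n\in\{1,2,\dots,10,12,14,16,18,20\}.
\]
\end{coro}

\begin{proof}
Let $n$ be the order of the image of $\Gal(\overline K/K)$ in $\Aut(E)$. By Theorem A, the possible values of $n$ are those listed. We show that the density is $1/n$.

It suffices to consider primes of good reduction and of degree one. At such a prime above $p$, the trace of Frobenius on $V\otimes\QQ_\ell$ is $a/p$ with $a\in\ZZ$, and the reduction is ordinary if and only if $p\nmid a$. The trace on $P$ is an integer. So the reduction is non-ordinary if and only if the trace on $T$ is an integer, necessarily of absolute value at most $21$.

If Frobenius acts non-trivially on $E$, it permutes the eigenspaces of $E$ without fixing any. Its trace on $T$ is then $0$. On the components of $G_X$ that act trivially on $E$, the trace on $T$ is not constant. By Chebotarev's theorem for $\ell$-adic Lie groups \cite{Se2}, the primes in these components at which the trace takes one of finitely many given values have density zero.
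\end{proof}

\begin{thebibliography}{DMOS}

\bibitem[An]{An} Y. Andr\'e, \emph{On the Shafarevich and Tate conjectures for hyperk\"ahler varieties}, Math. Ann. 305 (1996), 205--248.

\bibitem[BK]{BK} G. Banaszak, K. S. Kedlaya, \emph{Motivic Serre group and Sato--Tate conjecture}, arXiv:2302.13016.

\bibitem[BGS]{BGS} E. Bayer-Fluckiger, B. van Geemen, M. Sch\"utt, \emph{K3 surfaces with real or complex multiplication}, arXiv:2401.04072.

\bibitem[BT]{BT} E. Bayer-Fluckiger, L. Taelman, \emph{Automorphisms of even unimodular lattices and equivariant Witt groups}, J. Eur. Math. Soc. 22 (2020), 3467--3490.

\bibitem[BZ]{BZ} F. Bogomolov, Yu. Zarhin, \emph{Ordinary reduction of K3 surfaces}, Cent. Eur. J. Math. 7 (2009), 206--213.

\bibitem[D]{D} P. Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, part 2 (1979), 247--289.

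\bibitem[DMOS]{DMOS} P. Deligne, J. S. Milne, A. Ogus, K.-Y. Shih, \emph{Hodge cycles, motives, and Shimura varieties}, Lecture Notes in Math. 900, Springer, 1982.

\bibitem[EJ1]{EJ1} A.-S. Elsenhans, J. Jahnel, \emph{Frobenius trace distributions for K3 surfaces}, arXiv:2102.10620.

\bibitem[EJ2]{EJ2} A.-S. Elsenhans, J. Jahnel, \emph{On the component group of the algebraic monodromy group of a K3 surface}, arXiv:2304.07585.

\bibitem[FKRS]{FKRS} F. Fit\'e, K. S. Kedlaya, V. Rotger, A. V. Sutherland, \emph{Sato--Tate distributions and Galois endomorphism modules in genus $2$}, Compos. Math. 148 (2012), 1390--1442.

\bibitem[FKS]{FKS} F. Fit\'e, K. S. Kedlaya, A. V. Sutherland, \emph{Sato--Tate groups of abelian threefolds}, arXiv:2106.13759.

\bibitem[G]{G} B. van Geemen, \emph{Real multiplication on K3 surfaces and Kuga Satake varieties}, Michigan Math. J. 56 (2008), 375--399.

\bibitem[Hu]{Hu} R. Huang, \emph{Densities of Picard rank jumps for K3 surfaces over global fields}, arXiv:2610.06888.

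\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[OM]{OM} O. T. O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.

\bibitem[R]{R} J. Rizov, \emph{Complex multiplication for K3 surfaces}, arXiv:math/0508018.

\bibitem[Sa]{Sa} W. Sawin, \emph{Ordinary primes for abelian surfaces}, C. R. Math. Acad. Sci. Paris 354 (2016), 566--568.

\bibitem[Se1]{Se1} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.

\bibitem[Se2]{Se2} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981), 123--201.

\bibitem[Ta]{Ta} L. Taelman, \emph{Complex multiplication and Shimura stacks}, arXiv:1707.01236.

\bibitem[Tk]{Tk} S. G. Tankeev, \emph{Surfaces of type K3 over number fields and the Mumford--Tate conjecture. II}, Izv. Math. 59 (1995), 619--646.

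\bibitem[Z]{Z} Yu. G. Zarhin, \emph{Hodge groups of K3 surfaces}, J. Reine Angew. Math. 341 (1983), 193--220.

\end{thebibliography}

\end{document}
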